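\documentclass{scrartcl}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eqdist}{\stackrel{\mathrm{law}}{=}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\An}[1]{\| #1 \|_{\mathcal A}}

\title{Absolute Continuity of Solutions to Affine Stochastic Equations and of Furstenberg Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

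\maketitle

\begin{abstract}
Let $X$ be a nonconstant random vector in $\R^d$ that solves
$$X \eqdist AX+B,$$
where the invertible random matrix $A$ and the random vector $B$ are independent of $X$. Assume the usual contraction and logarithmic moment conditions, and that $A$ acts irreducibly. We prove that $X$ has a density unless the law of $(A,B)$ is concentrated on a set of Hausdorff dimension zero. The coefficients may be singular and unbounded, and $A$ need not be a similarity. The exception cannot be narrowed to atomic laws. The same argument gives the absolute continuity of the Furstenberg measure of every Zariski dense law on $SL_m(\R)$ that has a finite logarithmic moment and is not concentrated on a set of dimension zero.
\end{abstract}

\section{Introduction}

Many limit laws in probability are known only through a distributional equation
\begin{equation}\label{eq:ST} X \eqdist \sum_{j=1}^N T_jX_j+B, \end{equation}
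in which the $X_j$ are independent copies of $X$, independent of the coefficients. A basic question about such a law is whether it has a density. When $\E N>1$, iteration writes $X$ as a sum of exponentially many conditionally independent terms, and this is a strong source of regularity. Biggins and Grey \cite{BG} and Liu \cite{Liu} used it for nonnegative weights, Leckey \cite{Leckey} for systems of equations, and Damek and Mentemeier \cite{DM} for complex weights.

We study the case without branching, $N=1$, that is, the equation
\begin{equation}\label{eq:affine} X \eqdist AX+B \end{equation}
in $\R^d$. Its solutions include perpetuities, the stationary laws of autoregressive and GARCH processes, and self-similar and self-affine measures; see \cite{BDM}. A nonconstant solution on the line is either absolutely continuous or singular continuous \cite{Gri,AIR}. Both cases occur, and telling them apart is a notoriously hard problem. It contains that of Bernoulli convolutions \cite{Erdos}. It is therefore natural to ask how much randomness in $(A,B)$ forces a density. The general sufficient conditions known to us rely on an absolutely continuous component or on Fourier decay of the coefficients; see \cite{AIR,BLM,BDM}.

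We show that any positive Hausdorff dimension is enough, in every dimension $d$ and for arbitrary irreducible matrices. The regularity is a feature of the limit: the law after finitely many iterations can be singular for every number of iterations. The result is a case of a theorem on products of random matrices, which also covers Furstenberg measures.

The closest earlier result is due to Hochman \cite{Hochman}. He proved that a compact family of contracting similarities of $\R$ with positive dimension has an attractor that is a point or has dimension one. We obtain positive Lebesgue measure, and for affine maps of $\R^d$. Absolute continuity for finitely supported coefficients is known for typical parameters \cite{Sol,Shm}, and under arithmetic or spectral gap assumptions; see \cite{Varju,LV,KK} for similarities and \cite{Bourgain,BQ2,Kittle} for Furstenberg measures. We prove nothing about finitely supported coefficients. Two special cases of our results are within reach of other tools. If $A$ is constant, $X$ is an infinite convolution. In simple and in perfect Lie groups, suitable Frostman conditions make convolution powers smooth \cite{Saxce,BS}. Neither mechanism is available for a general equation \eqref{eq:affine}, and we use no sum-product estimate.

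The idea of the proof is as follows. Let $|\xi|\approx2^n$. The $k$-th coefficient of the iterated equation moves the phase $\ip{\xi,X}$ by an amount of order one through its binary digits at depth $\log_2|(A_1\cdots A_k)^\top\xi|$. As $k$ increases, this depth runs from $n$ down to $0$. So, in positive dimension, order $n$ coefficients contribute independent fluctuations, and they take over the role of the branches in \eqref{eq:ST}. Linearizing and collecting fluctuations at one scale from many steps is the variance summation method of Kittle \cite{Kittle} and Kittle and Kogler \cite{KK}, which builds on work of Hochman and of Varj\'u \cite{Varju}. Those papers treat conformal maps. For general matrices, the sequence of depths depends on the direction of $\xi$, and thin sets of directions, located by the future of the product, cannot be neglected. We cut frequency space into random pieces on which the whole sequence of depths is fixed, in the spirit of H\"ormander's slowly varying metrics \cite{Hor}. We show that this costs little in $L^1$, and we obtain cancellation for all sequences of depths at once.

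Section \ref{sect:Results} contains the assumptions, the results and some examples. Section \ref{sect:Proofs} contains the proofs.

\section{Statement of Results}\label{sect:Results}

\subsection{Solutions to affine stochastic equations}

Let $(A_k,B_k)_{k\ge1}$ be i.i.d.\ copies of a random element $(A,B)$ of $GL_d(\R)\times\R^d$. We assume
\begin{equation}\label{a1}\tag{A1}
\E\big[\log_+\|A\|+\log_+\|A^{-1}\|+\log_+|B|\big]<\infty,\qquad \lim_{k\to\infty}\tfrac1k\E\log\|A_1\cdots A_k\|<0.
\end{equation}
Then $X=\sum_{k\ge1}A_1\cdots A_{k-1}B_k$ converges a.s., and its law is the only solution of \eqref{eq:affine}; see \cite{BDM}. Our nondegeneracy assumption is
\begin{equation}\label{a2}\tag{A2}
\begin{gathered}
\text{no linear subspace other than $\{0\}$ and $\R^d$ is a.s.\ invariant under $A$,}\\
\text{and there is no $x\in\R^d$ with $Ax+B=x$ a.s.}
\end{gathered}
\end{equation}
The second part says that $X$ is not constant. A measure is called \emph{zero-dimensional} if it is concentrated on a Borel set of Hausdorff dimension zero.

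\subsubsection{Products of random matrices}

Let $G,G_1,G_2,\dots$ be i.i.d.\ with law $\mu$ on $GL_m(\R)$, $m\ge2$. Let $\Gamma$ be the semigroup generated by $\supp\mu$ and the identity $I$, and let $\lambda_1\ge\dots\ge\lambda_m$ be the Lyapunov exponents. Assume
\begin{equation}\label{b1}\tag{B1}
\E\log\max(\|G\|,\|G^{-1}\|)<\infty\quad\text{and}\quad\lambda_1>\lambda_2.
\end{equation}
By the theorem of Oseledets \cite{Viana}, the vectors $\zeta$ for which $(G_1\cdots G_k)^\top\zeta$ has exponential growth rate at most $\lambda_2$ form a random hyperplane. Let $Z_0$ be the orthogonal line, a point of the projective space $\Proj$ of $\R^m$. Define $Z_k$ in the same way from $G_{k+1},G_{k+2},\dots$. Then $Z_{k-1}=G_kZ_k$, so the law $\nu$ of $Z_0$ is $\mu$-stationary. It is the \emph{Furstenberg measure} of $\mu$.

We assume that there are $p,s>0$ and a compactly supported probability measure $\mu_0$ on $GL_m(\R)$ such that
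\begin{equation}\label{c1}\tag{C1}
\mu\ge p\mu_0\quad\text{and}\quad \sup_{g,\,r>0}r^{-s}\mu_0(B(g,r))<\infty.
\end{equation}
Such a $\mu_0$ exists whenever $\mu$ is not zero-dimensional. Indeed, the points where the lower local dimension of $\mu$ vanishes form a set of dimension zero \cite{Falconer}. So $\mu(B(g,r))\le Cr^s$ holds for all $r$ and all $g$ in some compact set of positive measure, and we condition $\mu$ on that set.

Call a matrix $D$ \emph{tangent} if it is a limit of matrices $(g^{-1}g'-I)/\|g^{-1}g'-I\|$ with distinct $g,g'\in\supp\mu_0$ and $\|g-g'\|\to0$. The tangent matrices form a compact set. Put
$$\mathcal D_D:=\operatorname{span}\{g^{-1}Dg:g\in\Gamma\},\qquad \mathcal O:=\{\R z\in\Proj:\ \R z+\mathcal D_Dz=\R^m\text{ for all tangent }D\}.$$
By compactness, $\mathcal O$ is open. Conjugation by $g\in\Gamma$ maps $\mathcal D_D$ into, and hence onto, itself. Therefore $g\mathcal O=\mathcal O$. Our last assumption is a discrete analogue of H\"ormander's bracket condition:
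\begin{equation}\label{c2}\tag{C2}\nu(\mathcal O)=1.\end{equation}

\subsection{Results}

\begin{theorem}\label{thm:affine}
Suppose \eqref{a1} and \eqref{a2}. If the law of $(A,B)$ is not zero-dimensional, then the law of $X$ is absolutely continuous.
\end{theorem}

We deduce this from the following result.

\begin{theorem}\label{thm:main}
Suppose \eqref{b1}, \eqref{c1} and \eqref{c2}. Then $\nu$ is absolutely continuous with respect to the rotation invariant measure on $\Proj$.
\end{theorem}

For compactly supported, uniformly contracting affine maps, the proof also gives some smoothness of the density; see Remark \ref{rem:besov}.

\begin{corollary}\label{cor:furstenberg}
Let $\mu$ be a probability measure on $SL_m(\R)$, or on the symplectic subgroup if $m$ is even, whose support generates a Zariski dense subgroup. Suppose that $\E\log\|G\|<\infty$ and that $\mu$ is not zero-dimensional. Then the unique $\mu$-stationary measure on $\Proj$ is absolutely continuous.
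\end{corollary}

\begin{corollary}\label{cor:sets}
Let $\Phi$ be a compact set of invertible affine contractions of $\R^d$ with positive Hausdorff dimension. Suppose that the maps have no common fixed point and that their linear parts have no common invariant subspace other than $\{0\}$ and $\R^d$. Then the attractor, the nonempty compact set $F$ with $F=\bigcup_{g\in\Phi}g(F)$, has positive Lebesgue measure.
\end{corollary}

In Theorem \ref{thm:affine}, it is not enough that the coefficients have no atoms.

\begin{proposition}\label{prop:singular}
There is a bounded real random variable $B$ without atoms such that the solution of $X\eqdist\frac13X+B$ is singular.
\end{proposition}

\subsection{Examples}

\subsubsection*{Real and complex perpetuities}

For $d=1$, the first part of \eqref{a2} is void. For instance, the stationary squared volatility of a GARCH(1,1) process solves \eqref{eq:affine} with $A=\alpha_1Y^2+\beta_1$ and $B=\alpha_0$, where $\alpha_0,\alpha_1,\beta_1>0$ and $\E\log A<0$. It has a density as soon as the law of the innovation $Y$ is not zero-dimensional. For complex $A$ and $B$, the first part of \eqref{a2} holds on $\C\simeq\R^2$ if and only if $\P(A\notin\R)>0$. This case is the counterpart of \cite{DM} without branching.

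\subsubsection*{Autoregressive processes with singular noise}

Let $A$ be a fixed invertible matrix with spectral radius less than one. Let $B=Yb$, where $b,Ab,\dots,A^{d-1}b$ span $\R^d$, and $Y$ is real with $\E\log_+|Y|<\infty$ and a law that is not zero-dimensional. Here \eqref{a2} may fail. But in the embedding of Section \ref{sect:affine}, every tangent matrix is a constant vector field proportional to $A^{-1}b$, and its conjugates $A^{-k}b$ span $\R^d$. So Theorem \ref{thm:main} applies, and $X$ has a density.

In particular, let $d=1$, $A=1/3$, and let $B$ have the Cantor distribution. The Fourier computation at the start of Section \ref{sect:Proofs} shows that every partial sum of the series for $X$ is singular. Nevertheless, $X$ is absolutely continuous.

\subsubsection*{Random continued fractions}

The equation $X\eqdist Y-1/X$ describes the stationary measure of the transfer matrices $\big(\begin{smallmatrix}Y&-1\\1&0\end{smallmatrix}\big)$ of the one-dimensional Anderson model. If $Y$ is not constant, they generate a group containing nontrivial upper and lower unipotent matrices, which is Zariski dense in $SL_2(\R)$. Hence $X$ has a density whenever $\E\log_+|Y|<\infty$ and the law of $Y$ is not zero-dimensional.

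\section{Proofs}\label{sect:Proofs}

We first construct the singular example.

\begin{proof}[Proof of Proposition \ref{prop:singular}]
Let $B=\sum_{j\ge1}3^{-n_j}\epsilon_j$, where the $\epsilon_j$ are i.i.d.\ uniform on $\{0,2\}$ and $n_1<n_2<\cdots$ are integers chosen inductively. This law has no atoms. Let $X^{(J)}$ be the perpetuity obtained by keeping only $j\le J$ in each $B_k$, so that $|X-X^{(J)}|\le5\cdot3^{-n_{J+1}}$.

For $n\ge n_J$, the characteristic function of $X^{(J)}$ at $\pi3^n$ has modulus $\prod_{r\ge1}\cos(\pi3^{-r})^J>0$. So $X^{(J)}$ is not absolutely continuous. It is a series of independent discrete variables, hence singular by the law of pure types \cite{JW}. Take a compact null set $F_J$ with $\P(X^{(J)}\notin F_J)\le2^{-J}$. Choose $n_{J+1}$ so large that the closed $5\cdot3^{-n_{J+1}}$-neighbourhood of $F_J$ has Lebesgue measure at most $2^{-J}$. Then $X$ lies a.s.\ in the upper limit of these neighbourhoods, which is a null set.
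\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

From now on, logarithms and Lyapunov exponents are taken to base $2$, and $d=m-1$. Choose $N_0\ge2$ that bounds $\|g\|$ and $\|g^{-1}\|$ on $\supp\mu_0$, and put
$$h(g):=\log\max(\|g\|,\|g^{-1}\|,N_0).$$
Let $z_k\in Z_k$ be unit vectors, with signs chosen consistently, and define
$$\hat G_k:=G_k/|G_kz_k|,\qquad M_{k,l}:=\hat G_{k+1}\cdots\hat G_l,\qquad\text{so that}\quad M_{k,l}z_l=z_k .$$
Note that $\log\|\hat G_k^{\pm1}\|\le2h(G_k)$. Fix $0<\gamma<\lambda_1-\lambda_2$ and put $M^\wedge_{k,l}:=2^{\gamma(l-k)}\wedge^2M_{k,l}$.

\begin{lemma}\label{lem:tempered}
For every $\beta>0$,
$$\Lambda_1:=\sup_{0\le k\le l}2^{-\beta l}\max\big(\|M_{k,l}\|,\|M^\wedge_{k,l}\|\big)<\infty\quad\text{a.s.}$$
Moreover, if $\zeta\perp z_0$, then $M_{0,l}^\top\zeta\perp z_l$ and $|M_{0,l}^\top\zeta|\le\|\wedge^2M_{0,l}\|\,|\zeta|$.
\end{lemma}

\begin{proof}
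The modulus of $\det G_1^\top$ is the product of $|G_1z_1|$ and the Jacobian of $G_1^\top:z_0^\perp\to z_1^\perp$. On these hyperplanes the exponents are $\lambda_2,\dots,\lambda_m$. Hence $\E\log|G_1z_1|=\lambda_1$, and the ergodic theorem gives $\sum_{k<i\le l}\log|G_iz_i|=(l-k)\lambda_1+o(l)$, uniformly in $k\le l$.

Choose $r$ with $\E\log\|G_1\cdots G_r\|<r(\lambda_1+\beta/2)$ and cut the product at the multiples of $r$. The law of large numbers and $\max_{i\le l}h(G_i)=o(l)$ give
$$\log\|G_{k+1}\cdots G_l\|\le(l-k)(\lambda_1+\beta/2)+o(l),$$
uniformly in $k\le l$. The same holds for $\wedge^2$, with $\lambda_1+\lambda_2$ in place of $\lambda_1$. Thus $\Lambda_1<\infty$.

Finally, $\ip{M_{0,l}^\top\zeta,z_l}=\ip{\zeta,z_0}=0$. For a unit vector $v$, we have $|\ip{\zeta,M_{0,l}v}|\le|\zeta|\,|M_{0,l}v\wedge z_0|$, and $M_{0,l}v\wedge z_0=(\wedge^2M_{0,l})(v\wedge z_l)$.
\end{proof}

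\subsubsection*{Resampling at a given scale}

Write $\mu=p\mu_0+(1-p)\mu_1$. We construct $G$ together with copies $G^{(i)}$, $i\in\N$. With probability $1-p$, draw $G$ from $\mu_1$ and let $G^{(i)}=G$. With probability $p$, draw $G$ from $\mu_0$, and draw $G^{(i)}$ from $\mu_0$ conditioned on the dyadic cube in $\R^{m^2}$ of side $2^{-i-i_0}$ that contains $G$. Each $G^{(i)}$ has law $\mu$, and $h(G^{(i)})=h(G)$. Put $D^{(i)}:=G^{-1}G^{(i)}-I$. We fix $i_0$ so large that
$$\|D^{(i)}\|\le2^{-i}\quad\text{and}\quad\|(G^{(i)})^{-1}G-I\|\le2^{-i}.$$
The construction is carried out independently for each $G_k$, which defines $G_k^{(i)}$ and $D_k^{(i)}$.

\begin{lemma}\label{lem:scales}
There are $a,c_1\in(0,1/4)$ such that the set
$$\mathcal S:=\{i\in\N:\P(\|D^{(i)}\|\ge c_12^{-i})\ge c_1\}$$
satisfies $\#(\mathcal S\cap[2an,n])\ge c_1n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $Y$ have law $\mu_0$, let $\mathcal C_i$ be the dyadic cube of side $2^{-i}$ containing $Y$, and let $H_i$ be the Shannon entropy of $\mathcal C_i$. By \eqref{c1}, $si-O(1)\le H_i\le m^2i+O(1)$. Let $Y'$ be a conditionally independent copy of $Y$ given $\mathcal C_i$. For an integer $b\ge1$, put $\pi_i:=\P(|Y-Y'|_\infty>2^{-i-b})$.

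Given $Y'$, the cube $\mathcal C_{i+b}$ has at most $2^{bm^2}$ possible values, and at most $3^{m^2}$ on the event $|Y-Y'|_\infty\le2^{-i-b}$. As in Fano's inequality,
$$H_{i+b}-H_i=H(\mathcal C_{i+b}\mid Y')\le1+m^2\log3+bm^2\pi_i .$$
Take $a=s/(8m^2)$, and take $b$ with $bs/4\ge1+m^2\log3$. Sum over $i\in[2an+i_0,n+i_0]$. The left side telescopes to at least $\frac34bsn-O(1)$. Hence $\sum\pi_i\ge sn/(2m^2)-O(1)$, so that $\pi_i\ge s/(4m^2)$ for at least $sn/(5m^2)$ of these indices when $n$ is large. Since $\|Y^{-1}Y'-I\|\ge|Y-Y'|_\infty/N_0$, the lemma follows.
\end{proof}

The next lemma says that a bounded number of resampled steps can move the line $Z_k$ in all directions. For integers $l\ge L_0$, call the time $l$ \emph{$i$-visible} if there is $l'\in[l-L_0,l)$ such that
\begin{equation}\label{eq:visible}
\max_{l'<k\le l}\big|\ip{M_{l',k}^\top\zeta,\,D_k^{(i)}z_k}\big|\ \ge\ \frac{2^{-i}}{L_0}\,|\zeta|\qquad\text{for all }\zeta\perp z_{l'} .
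\end{equation}
This event depends only on $Z_l$ and on $(G_k,G_k^{(i)})$, $l-L_0<k\le l$.

\begin{lemma}\label{lem:visible}
For each compact set $\mathcal K\subset\mathcal O$ there is $L_0\ge2$ such that, for all $i\in\mathcal S$ with $i\ge L_0$ and all $Z\in\mathcal K$,
$$\P(l\text{ is $i$-visible}\mid Z_l=Z)\ge1/L_0 .$$
\end{lemma}

\begin{proof}
Suppose not. Then there are counterexamples $(i,Z^{(i)})$ for a sequence of values $L_0\to\infty$. Along a subsequence, $Z^{(i)}\to Z\in\mathcal K$, and the law of $(G,2^iD^{(i)})$ converges to a law $\kappa$ with first marginal $\mu$. By the definition of $\mathcal S$, the support of $\kappa$ contains a pair $(g_0,D_0)$ with $D_0\ne0$. The matrix $D_0/\|D_0\|$ is tangent.

Consider the Markov chain on pairs consisting of a line and a subspace that contains it, with steps
$$(\R z,V)\mapsto\big(\R Gz,\ G(V+\R Dz)\big),\qquad(G,D)\text{ with law }\kappa,$$
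and initial state $(Z,Z)$. The line stays in $\mathcal O$, and $\dim V$ does not decrease. If $V\ne\R^m$, the definition of $\mathcal O$ provides a product $g$ of $r\ge0$ elements of $\supp\mu$ with $D_0gz\notin gV$. This condition is open in $(g,D_0)$. So $\dim V$ increases within $r+1$ steps with positive probability. By induction, there is $\ell$ such that $V=\R^m$ after $\ell$ steps with positive probability.

Number these steps $k=l,l-1,\dots,l'+1$, where $l'=l-\ell$, and call the pairs $(G_k,D_k)$. The final subspace is spanned by $z_{l'}$ and the vectors $M_{l',k}D_kz_k$. It equals $\R^m$ exactly when
$$\min_{|\zeta|=1,\ \zeta\perp z_{l'}}\ \max_{l'<k\le l}|\ip{M_{l',k}^\top\zeta,D_kz_k}|>0 .$$
The left side is a continuous function of $Z$ and the $\ell$ pairs. By the portmanteau theorem, there is $c>0$ such that, along the subsequence, its value for $Z^{(i)}$ and the pairs $(G_k,2^iD_k^{(i)})$ eventually exceeds $c$ with probability at least $c$. This is a contradiction once $L_0\ge\max(\ell,1/c)$.
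\end{proof}

\subsubsection*{Choice of constants and the main estimate}

We group the steps into blocks of length $L$. Block $t\ge0$ consists of the indices $k$ with $tL<k\le(t+1)L$, and we put
$$\Delta_t:=2\sum_{k\text{ in block }t}h(G_k)\ \ge\ 2L .$$
The constants are fixed in the following order.
\begin{enumerate}
\item Take an integer $C_0>2\E h(G)$, and put $\eta:=c_1\gamma/24$ and $c_2:=c_1\gamma/(36C_0)$.
\item Using \eqref{c2}, take a Lipschitz function $f:\Proj\to[0,1]$ with compact support $\mathcal K\subset\mathcal O$ and $\int(1-f)\,d\nu<\eta/(2C_0)$. Let $L_0$ be given by Lemma \ref{lem:visible}.
\item Take a multiple $L\ge4$ of $L_0$ so large that
\begin{equation}\label{eq:L}
\E\big[\Delta_0\Ind\{\Delta_0>C_0L\}\big]<\eta L,\qquad(1-1/L_0)^{c_2L/(2L_0)}\le2^{-C_0-8}.
\end{equation}
The first inequality holds for large $L$ by the law of large numbers in $L^1$.
\item Take a small $\beta\in(0,\gamma/2)$, specified below, and an arbitrary $R\ge1$.
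\end{enumerate}

We work in the chart $Z_0=\R(X,1)$, $X\in\R^d$, with $z_0=(X,1)/\sqrt{1+|X|^2}$. Put $|X|=\infty$ if $Z_0$ is outside the chart. By the ergodic theorem, the random variables
\begin{align*}
\Lambda_2&:=\sup_{T\ge1}\ \max\Big(\sum_{t<T}(\Delta_t-C_0L),\ \sum_{t<T}\big(\Delta_t\Ind\{\Delta_t>C_0L\}-\eta L\big)\Big),\\
\Lambda_3&:=\sup_{J\ge1}\ \sum_{r=1}^J\Big(1-f(Z_{rL_0})-\frac\eta{2C_0}\Big)
\end{align*}
are a.s.\ finite. Define
$$\Lambda:=\max(\Lambda_1,\Lambda_2,\Lambda_3,|X|),\qquad\Theta:=\min\big(1,(R+1-\Lambda)_+\big),\qquad\phi(\xi):=\E\big[\Theta e^{\imag\ip{\xi,X}}\big].$$
The weight $\Theta$ is a function of $(G_k)_{k\ge1}$. As $R\to\infty$, it increases to the indicator that $Z_0$ lies in the chart.

Let $\chi$ be a smooth radial function, nonincreasing in the radius, that equals $1$ on the ball of radius $1/2$ and vanishes outside the unit ball. We use it on both $\R^d$ and $\R^m$. Put $\psi_n(\xi):=\chi(2^{-n}\xi)-\chi(2^{1-n}\xi)$ for $\xi\in\R^d$. Write $\An F$ for the $L^1$ norm of the inverse Fourier transform of $F$. This norm is unchanged by linear changes of variable and by multiplication with characters.

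\begin{proposition}\label{prop:main}
There are $c>0$ and $\beta>0$ such that, for every $R$, we have $\An{\psi_n\phi}\le2^{-cn}$ for all large $n$.
\end{proposition}

To prove this, fix a large $n$ and put
$$T:=\lceil2n/(\gamma L)\rceil,\qquad K:=TL\le3n/\gamma,\qquad Q:=2^{\beta K},\qquad\delta:=2^{-an},\qquad\rho:=2^{-an/2}.$$
Constants $C$ are deterministic and independent of $n$. The symbol $Q^*$ stands for a power of $Q$ whose exponent depends only on $d$ and may change from line to line. For large $n$, such powers absorb constants and powers of $n$. We take $\beta$ so small that $Q^*\rho\to0$ for each of the finitely many exponents that occur. In particular, $Q^*\delta\le\rho$.

\subsubsection*{Decomposition of the frequencies}

Define linear maps $U_k:\R^d\to\R^m$ by
$$U_k\xi:=M_{0,k}^\top\zeta,\qquad\zeta:=\sqrt{1+|X|^2}\,\big(\xi,-\ip{\xi,X}\big).$$
The vector $U_k\xi$ is the frequency $\xi$ as seen at time $k$. It is orthogonal to $z_k$, and $|U_0\xi|\ge|\xi|$. Within a block,
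\begin{equation}\label{eq:inblock}
\big|\log|U_k\xi|-\log|U_{tL}\xi|\big|\le\Delta_t\qquad\text{for }tL\le k\le(t+1)L,\ \xi\ne0 .
\end{equation}

Put $j_*:=\lceil an/L\rceil$. We use the partition of unity on $\R^m$ given by
$$\chi_{j_*}:=\chi(2^{-j_*L}\,\cdot),\qquad\chi_j:=\chi(2^{-jL}\,\cdot)-\chi(2^{-(j-1)L}\,\cdot)\quad(j>j_*).$$
Let $J_{j_*}:=[-\infty,j_*L+1]$ and $J_j:=[(j-1)L-2,\,jL+1]$ for $j>j_*$. Each number lies in at most two of these intervals. For a sequence $\bj=(j_0,\dots,j_{T-1})$ of integers $j_t\ge j_*$, define
\begin{gather*}
\Pi_\bj(\xi):=\prod_{t<T}\chi_{j_t}(U_{tL}\xi),\qquad
\Xi_\bj:=\{\xi\in\supp\psi_n:\ \log|U_{tL}\xi|\in J_{j_t}\text{ for all }t<T\},\\
q(v)^2:=2^{-2n}|v|^2+\sum_{t<T}2^{-2j_tL}|U_{tL}v|^2\qquad(v\in\R^d).
\end{gather*}
Then $\sum_\bj\Pi_\bj=1$, and $\psi_n\Pi_\bj$ is supported in $\Xi_\bj$. The Euclidean norm $q$ depends on $\bj$, and $q\le2\sqrt{T+1}$ on $\Xi_\bj$.

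To each $\bj$ we attach deterministic resampling scales. Let
$$\sigma(j):=\min\{i\in\mathcal S:\ i\ge(j+C_0+1)L\}.$$
For $k$ in block $t<T$, put
$$D_k:=D_k^{(\sigma(j_t))},\qquad w_k(\xi):=\ip{U_k\xi,D_kz_k}.$$
Thus $\|D_k\|\le2^{-j_tL}\le\delta$. For $\eps\in\{0,1\}^K$, replace $G_k$ by $G_k(I+\eps_kD_k)$ for all $k\le K$. The new sequence is again i.i.d.\ with law $\mu$. Quantities computed from it carry a superscript $\eps$.

\begin{lemma}\label{lem:perturb}
For large $n$, the following holds a.s.\ for all $\bj$ and $\eps$. If $\min(\Lambda,\Lambda^\eps)\le R+2$, then $|\Lambda^\eps-\Lambda|\le\rho$. If $\Lambda\le R+2$, then for all $\xi\in\R^d$, $k\le K$ and $t<T$,
\begin{align}
|w_k(\xi)|&\le Q^2q(\xi),\label{eq:pa}\\
\Big|\ip{\xi,X^\eps-X}-\sum_{k\le K}\eps_kw_k(\xi)\Big|&\le\rho\,q(\xi),\label{eq:pb}\\
|U^\eps_{tL}\xi-U_{tL}\xi|&\le\rho\,2^{j_tL}q(\xi).\label{eq:pc}
\end{align}
\end{lemma}

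\begin{proof}
Suppose that $\Lambda\le R+2$. Put $E_k=\eps_kD_k$ for $k\le K$ and $E_k=0$ for $k>K$. Let $\tilde M_{k,l}:=\hat G_{k+1}(I+E_{k+1})\cdots\hat G_l(I+E_l)$. Telescoping gives
\begin{equation}\label{eq:duhamel}
\tilde M_{k,l}=M_{k,l}+\sum_{k<i\le l}M_{k,i}E_i\tilde M_{i,l}.
\end{equation}
At most $K$ terms are nonzero, and in these $\|M_{k,i}E_i\|\le(R+2)Q\delta$. Taking the maximum over $k$ for fixed $l$, we get first $\|\tilde M_{k,l}\|\le2(R+2)2^{\beta l}$ and then $\|\tilde M_{k,l}-M_{k,l}\|\le Q^*\delta\,2^{\beta l}$. The same argument applies to $M^\wedge_{k,l}$, because $\|\wedge^2(I+E_i)-I\|\le3\delta$.

Put $\tilde z_k:=\tilde M_{k,K}z_K$ for $k\le K$, and $\tilde z_k:=z_k$ for $k>K$. Then $\tilde z_k$ spans $Z_k^\eps$, and
$$|\tilde z_k-z_k|\le Q^*\delta,\qquad M^\eps_{k,l}=\frac{|\tilde z_l|}{|\tilde z_k|}\,\tilde M_{k,l}.$$
Hence $\Lambda_1$, $\Lambda_3$ and $|X|$ change by at most $Q^*\delta$. The variable $\Lambda_2$ does not change, because $h(G_k)$ does not. So far we have used only this invariance and $\|E_k\|\le\delta$. The argument therefore also applies with the two sequences exchanged, which proves the first assertion.

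For $k$ in block $t$, we have $U_k=M_{tL,k}^\top U_{tL}$. Therefore
\begin{equation}\label{eq:match}
\|D_k\|\,|U_k\xi|\le2^{-j_tL}(R+2)Q\,|U_{tL}\xi|\le Q^2q(\xi),
\end{equation}
which gives \eqref{eq:pa}. Let $e$ be the last basis vector of $\R^m$. We have $(X^\eps,1)=\tilde z_0/\ip{e,\tilde z_0}$ and $\zeta\perp z_0$. Applying \eqref{eq:duhamel} to $z_K$, we obtain
$$\ip{\xi,X^\eps-X}=\frac{\ip{e,z_0}}{\ip{e,\tilde z_0}}\,\ip{\zeta,\tilde z_0}=\frac{\ip{e,z_0}}{\ip{e,\tilde z_0}}\sum_{k\le K}\ip{U_k\xi,E_k\tilde z_k}.$$
The prefactor is $1+O(Q^*\delta)$. Together with \eqref{eq:match}, this gives \eqref{eq:pb}, and also $|\ip{\xi,X^\eps-X}|\le Q^*q(\xi)$.

Finally, for $l\le K$ and a scalar $\theta_l=1+O(Q^*\delta)$,
$$U_l^\eps\xi=\theta_l\,\tilde M_{0,l}^\top\Big(\zeta-\sqrt{1+|X|^2}\,\ip{\xi,X^\eps-X}\,e\Big),\qquad\tilde M_{0,l}^\top\zeta=U_l\xi+\sum_{i\le l}\tilde M_{i,l}^\top E_i^\top U_i\xi .$$
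By \eqref{eq:match}, $|U_l^\eps\xi-U_l\xi|\le Q^*(\delta|U_l\xi|+q(\xi))$. For $l=tL$ this gives \eqref{eq:pc}, because $|U_{tL}\xi|\le2^{j_tL}q(\xi)$ and $1\le\delta2^{j_tL}$.
\end{proof}

\subsubsection*{Cancellation on all pieces}

Averaging over $\eps$ will produce the factor $\prod_k(1+e^{\imag w_k})/2$. We control it through
$$W:=\sup_{\bj}\ \sup_{\xi\in\Xi_\bj}\ \prod_{k\le K}\max\big(|\cos(w_k(\xi)/2)|,\,1/2\big).$$
Put $c_3:=2^{-(3C_0+3)L}/L_0$.

\begin{lemma}\label{lem:gain}
For large $n$, we have $\P\big(\Lambda\le R+2,\ W>\cos(c_3/2)^{c_2T}\big)\le2^{-T}$.
\end{lemma}

\begin{proof}
Call block $t$ \emph{tame} if $\Delta_t\le C_0L$. Call it \emph{admissible} if $Z_l\in\mathcal K$ for at least half of the $L/L_0$ multiples $l$ of $L_0$ in the block. Say that it \emph{fails for $\bj$} if it is admissible and none of these times $l$ is $\sigma(j_t)$-visible.

\emph{Step 1: few blocks fail.} Fix $\bj$ and a set $\mathcal I$ of blocks. Reveal the coefficients and their resampled copies backwards in time, $L_0$ steps at once. By Lemma \ref{lem:visible}, a time $l$ with $Z_l\in\mathcal K$ is visible with conditional probability at least $1/L_0$. So all blocks in $\mathcal I$ fail for $\bj$ with probability at most $(1-1/L_0)^{|\mathcal I|L/(2L_0)}$.

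Let $\mathcal J$ be the set of all $\bj$ with $j_0\le n$ and $\sum_t|j_{t+1}-j_t|\le(C_0+3)T$. Counting the first term, the signs of the increments and their moduli gives $\#\mathcal J\le n2^{(C_0+5)T}$. There are $2^T$ sets $\mathcal I$. By \eqref{eq:L}, outside an event of probability $n2^{-2T}\le2^{-T}$, fewer than $c_2T$ blocks fail for each $\bj\in\mathcal J$. From now on we assume this and $\Lambda\le R+2$.

\emph{Step 2: the frequency passes through many scales of $\mathcal S$.} Let $\xi\in\Xi_\bj$ and $u_t:=\log|U_{tL}\xi|$, $0\le t\le T$. Then $n-2\le u_0\le n+C$. By Lemma \ref{lem:tempered}, $u_T\le u_0+(\beta-\gamma)K+C\le C$. By the definition of $\Xi_\bj$,
\begin{equation}\label{eq:levels}-1\le j_tL-\max(u_t,j_*L)\le L+2 .\end{equation}
With \eqref{eq:inblock}, this gives $|j_{t+1}-j_t|\le\Delta_t/L+2$. Since $\Lambda_2\le R+2$, it follows that $\bj\in\mathcal J$.

Assign to each $i\in\mathcal S\cap[2an,n]$ a block $t<T$ with
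$$u_{t+1}\le i-(2C_0+3)L<u_t .$$
Block $t$ receives at most $\Delta_t+1\le2\Delta_t$ scales. Since $\Lambda_2\le R+2$, the blocks that are not tame receive at most $2\eta K+C$ scales altogether. Since $\Lambda_3\le R+2$, at most $\eta T/C_0+C$ blocks are not admissible. The tame ones among them receive at most $2\eta K+C$ scales.

Now $4\eta K\le c_1n/2$. By Lemma \ref{lem:scales}, at least $c_1n/3$ scales go to tame admissible blocks. The number of such blocks that receive a scale is therefore at least $c_1n/(6C_0L)\ge2c_2T$. By Step 1, at least $c_2T$ of them do not fail for $\bj$.

\emph{Step 3: each of these blocks contributes.} Let $t$ be such a block, and let $i$ be a scale assigned to it. Then $j_*L<u_t\le i-(C_0+3)L$. So \eqref{eq:levels} gives $(j_t+C_0+1)L\le i$, and hence
$$u_t-1+(C_0+1)L\ \le\ \sigma(j_t)\ \le\ i\ <\ u_t+(2C_0+3)L .$$
The lower bound and \eqref{eq:inblock} give $|w_k(\xi)|\le1$ for all $k$ in the block. The block contains a $\sigma(j_t)$-visible multiple of $L_0$. Apply \eqref{eq:visible} to the vector $U_{l'}\xi$. We find $k$ in the block with
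$$|w_k(\xi)|\ge2^{u_t-C_0L-\sigma(j_t)}/L_0\ge c_3 .$$
For this $k$, the factor in the definition of $W$ is at most $\cos(c_3/2)$.
\end{proof}

\subsubsection*{The cost of the decomposition}

For a smooth function $F$ on $\R^d$, let $\|\nabla^rF(\xi)\|_q$ be the norm of its $r$-th derivative as a multilinear form on $(\R^d,q)$. Put $\tau:=Q^{-3}$ and
$$[F]_\xi:=\sum_{r=0}^{d+1}\frac{\tau^r}{r!}\,\|\nabla^rF(\xi)\|_q .$$
By the Leibniz rule, $[F_1F_2]_\xi\le[F_1]_\xi[F_2]_\xi$.

\begin{lemma}\label{lem:cost}
Suppose that $\Lambda\le R+2$. For each $\bj$, let $F_\bj$ be a smooth function supported in $\Xi_\bj$. Then
$$\sum_\bj\An{F_\bj}\le C\tau^{-d-1}n^{2d}\,\sup_\xi\sum_\bj[F_\bj]_\xi ,$$
where $[F_\bj]_\xi$ is computed with the norm $q$ belonging to $\bj$.
\end{lemma}

\begin{proof}
Let $\det q$ be the determinant of the Gram matrix of $q$. Pass to coordinates that are orthonormal for $q$ and integrate by parts $d+1$ times. This gives
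$$\An{F_\bj}\le C\tau^{-d-1}\sqrt{\det q}\int[F_\bj]_\xi\,d\xi .$$
Let $\mathcal L$ be the list of the $d+mT$ linear forms in $v$ given by the coordinates of $v$ and of $U_{tL}v$, $t<T$. Define a quadratic form, which does not depend on $\bj$, by
$$P_\xi(v):=\sum_{\ell\in\mathcal L}\frac{\ell(v)^2}{\max(|\ell(\xi)|,1)^2}.$$
If $\xi\in\Xi_\bj$, then $q^2\le4P_\xi$, so $\sqrt{\det q}\le2^d\sqrt{\det P_\xi}$. By the Cauchy--Binet formula,
$$\sqrt{\det P_\xi}\le\sum_{\ell_1,\dots,\ell_d\in\mathcal L}\frac{|\det(\ell_1,\dots,\ell_d)|}{\prod_{i=1}^d\max(|\ell_i(\xi)|,1)}.$$
On $\supp\psi_n$, we have $|\ell(\xi)|\le CQ2^n\le2^{3n}$. In each nonzero term, substitute $y_i=\ell_i(\xi)$. The integral of the term over $\supp\psi_n$ is then at most $(2+6n)^d$. There are at most $Cn^d$ terms, so $\int_{\supp\psi_n}\sqrt{\det P_\xi}\,d\xi\le Cn^{2d}$. Sum over $\bj$ under the integral.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
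For fixed $\bj$ and $\eps$, the resampled sequence has the same law as the original one. Insert $\sum_\bj\Pi_\bj=1$ in the definition of $\phi$, and average the $\bj$-th term over $\eps$. This gives the exact identity
$$\psi_n(\xi)\phi(\xi)=\sum_\bj\E\big[e^{\imag\ip{\xi,X}}F_\bj(\xi)\big],\qquad F_\bj(\xi):=\psi_n(\xi)\,2^{-K}\sum_\eps\Theta^\eps\,\Pi^\eps_\bj(\xi)\,e^{\imag\ip{\xi,X^\eps-X}} .$$
Only finitely many $\bj$ contribute, because $|U_k\xi|\le2^{3n}$ for $k\le K$ when $\Theta\psi_n(\xi)\ne0$. If $\Lambda>R+2$, then all $\Theta^\eps$ vanish by Lemma \ref{lem:perturb}. Hence
\begin{equation}\label{eq:mink}
\An{\psi_n\phi}\le\E\Big[\Ind\{\Lambda\le R+2\}\sum_\bj\An{F_\bj}\Big].
\end{equation}

Suppose that $\Lambda\le R+2$. We first check that $F_\bj$ is supported in $\Xi_\bj$. If $\psi_n(\xi)\Pi_\bj^\eps(\xi)\ne0$, then $|U_{tL}^\eps\xi|\le2^{j_tL}$ for all $t<T$. By \eqref{eq:pc}, $q(\xi)\le\sqrt{T+1}\,(1+\rho q(\xi))$, so $q(\xi)\le2\sqrt{T+1}$. Then \eqref{eq:pc} gives $|U_{tL}^\eps\xi-U_{tL}\xi|\le2^{(j_t-1)L-2}$, and therefore $\xi\in\Xi_\bj$.

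Now fix $\xi\in\Xi_\bj$ and drop it from the notation $[\,\cdot\,]_\xi$. We compare $F_\bj$ with
$$F_\bj^0:=\psi_n\,\Theta\,\Pi_\bj\prod_{k\le K}\frac{1+e^{\imag w_k}}2=\psi_n\,2^{-K}\sum_\eps\Theta\,\Pi_\bj\,e^{\imag\sum_k\eps_kw_k}.$$
The definition of $q$ gives $[\psi_n]\le2$ and, for a fixed constant $C_1$,
$$[\chi_{j_t}\circ U_{tL}]\le\alpha_t(j_t):=\chi_{j_t}(U_{tL}\xi)+C_1\tau .$$
By \eqref{eq:pa}, we have $[e^{\imag w_k}]\le e^{1/Q}$ and $[(1+e^{\imag w_k})/2]\le|\cos(w_k(\xi)/2)|+1/Q$. Since $K/Q\to0$,
$$\big[e^{\imag\sum_k\eps_kw_k}\big]\le2\qquad\text{and}\qquad[F_\bj^0]\le4W\prod_{t<T}\alpha_t(j_t).$$

Let $r_\eps$ be the linear form in $\xi$ whose modulus is bounded in \eqref{eq:pb}, and put $\rho':=Q\rho$. Lemma \ref{lem:perturb} and $q(\xi)\le2\sqrt{T+1}$ give
$$|\Theta^\eps-\Theta|\le\rho',\qquad[e^{\imag r_\eps}-1]\le\rho',\qquad[\chi_{j_t}\circ U^\eps_{tL}-\chi_{j_t}\circ U_{tL}]\le\rho' .$$
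Expanding the products, we obtain
$$[F_\bj-F_\bj^0]\le4\Big((1+\rho')^2\prod_{t<T}\big(\alpha_t(j_t)+\rho'\big)-\prod_{t<T}\alpha_t(j_t)\Big).$$

For fixed $\xi$, the sequences $\bj$ with $\xi\in\Xi_\bj$ form a product set with at most two values in each coordinate. The sum of $\alpha_t$ over these values is at most $1+2C_1\tau$. The sums over $\bj$ thus factorize. Since $T\tau\to0$ and $T\rho'\to0$, we get
$$\sum_\bj[F_\bj]_\xi\le C(W+T\rho').$$
Now \eqref{eq:mink}, Lemma \ref{lem:cost} and Lemma \ref{lem:gain} yield
$$\An{\psi_n\phi}\le Q^*\big(\cos(c_3/2)^{c_2T}+2^{-T}+2^{-an/2}\big).$$
For large $n$, the bracket is at most $2^{-2cn}$, where $c>0$ depends neither on $\beta$ nor on $R$. As $Q\le2^{3\beta n/\gamma}$, we can choose $\beta$ so that $Q^*\le2^{cn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:main}, the functions $\chi(2^{-n}\,\cdot)\,\phi$ form a Cauchy sequence for $\An{\cdot}$. They converge pointwise to $\phi$. So $\phi$ is the Fourier transform of an integrable function, and the measure $\E[\Theta\Ind\{X\in\cdot\}]$ has a density. Letting $R\to\infty$, we see that the restriction of $\nu$ to the chart is absolutely continuous. The assumptions are preserved under permutations of the coordinates, and the $m$ charts obtained in this way cover $\Proj$.
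\end{proof}

\subsection{Proofs of Theorem \ref{thm:affine} and of the corollaries}\label{sect:affine}

We identify the affine map $x\mapsto Ax+B$ with the matrix $G=\big(\begin{smallmatrix}A&B\\0&1\end{smallmatrix}\big)$ of size $m=d+1$. Under \eqref{a1}, the moment condition in \eqref{b1} holds. Let $X_k$ be the perpetuity built from the coefficients with index greater than $k$. The matrix $(G_1\cdots G_k)^\top$ fixes $(0,1)$, and it maps
$$(\xi,-\ip{\xi,X})\mapsto(\xi_k,-\ip{\xi_k,X_k}),\qquad\xi_k:=(A_1\cdots A_k)^\top\xi .$$
The stationary sequence $(X_k)$ is a.s.\ bounded along a subsequence, so these vectors have a negative growth rate. Thus $\lambda_1=0>\lambda_2$ and $Z_0=\R(X,1)$.

A tangent matrix has last row zero, and we view it as an affine vector field on $\R^d$. Condition \eqref{c2} holds if $\{D'(x):D'\in\mathcal D_D\}=\R^d$ for all $x\in\R^d$ and all tangent $D$.

\begin{proof}[Proof of Theorem \ref{thm:affine}]
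It remains to verify \eqref{c2}. Let $\mathcal D=\mathcal D_D$, and let $\Gamma'$ be the group generated by $\Gamma$. The space $\mathcal D$ is nonzero and invariant under conjugation by $\Gamma'$. The constant fields in $\mathcal D$ form a subspace of $\R^d$ that is invariant under the linear parts $A_g$, $g\in\Gamma'$. If this subspace is nonzero, it equals $\R^d$ by \eqref{a2}, and we are done.

Suppose that it is zero. Then the map sending a field $D'$ to its linear part $S_{D'}$ embeds $\mathcal D$ in the $\Gamma'$-module $\operatorname{End}(\R^d)$. By Chevalley's theorem \cite{Chev}, tensor products of finite-dimensional semisimple representations of a group are semisimple in characteristic zero. Since $\R^d$ is irreducible, $\mathcal V:=\operatorname{Hom}(\mathcal D,\R^d)$ is semisimple for the action $(gF)(D')=A_gF(g^{-1}D'g)$.

Define $\mathrm{ev}_x\in\mathcal V$ by $\mathrm{ev}_x(D')=D'(x)$. Then $g\,\mathrm{ev}_x=\mathrm{ev}_{gx}$. The map $x\mapsto\mathrm{ev}_x$ is affine, with linear part $\iota(v)(D')=S_{D'}v$. The map $\iota$ is equivariant and nonzero, hence injective. Let $\mathcal V'$ be an invariant complement of $\iota(\R^d)$ in $\mathcal V$. Exactly one $x$ satisfies $\mathrm{ev}_x\in\mathcal V'$. This $x$ is fixed by $\Gamma'$, which contradicts \eqref{a2}.
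\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:furstenberg}]
A Zariski dense subsemigroup of either group is strongly irreducible and proximal. Hence $\lambda_1>\lambda_2$ and the stationary measure on $\Proj$ is unique; see \cite{BQ}. A tangent matrix $D$ belongs to the Lie algebra $\mathfrak g$ of the group. By Zariski density, $\mathcal D_D$ is a nonzero ideal of $\mathfrak g$. Since $\mathfrak g$ is simple, $\mathcal D_D=\mathfrak g$. Finally, $\mathfrak gz=\R^m$ for all $z\ne0$, so $\mathcal O=\Proj$ and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
By Frostman's lemma \cite{Falconer}, $\Phi$ carries a probability measure that is not zero-dimensional. Average it with a probability measure whose support is $\Phi$. The resulting law satisfies \eqref{a1} and \eqref{a2}, and $X$ takes its values in the attractor. Apply Theorem \ref{thm:affine}.
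\end{proof}

\begin{remark}\label{rem:besov}
In Theorem \ref{thm:affine}, suppose in addition that the law of $(A,B)$ has compact support in $GL_d(\R)\times\R^d$ and that $\|A\|\le\theta<1$ a.s. Then the density of $X$ belongs to the Besov space $B^c_{1,\infty}(\R^d)$ for some $c>0$. In particular, it lies in $L^r$ for some $r>1$, and the characteristic function of $X$ decays like a power.
\end{remark}

\begin{proof}[Proof of Remark \ref{rem:besov}]
The $X_k$ are bounded, $\|M_{k,l}\|\le C$ and $\|\wedge^2M_{k,l}\|\le C\theta^{l-k}$. Choose $\gamma<-\log\theta$, choose $C_0$ larger than twice the maximum of $h$ on $\supp\mu$, and choose $f=1$ on $\supp\nu$. Then $\Lambda$ is bounded by a constant, so $\Theta=1$ for large $R$. Proposition \ref{prop:main} is now the asserted Besov estimate. The $L^r$ bound follows from Bernstein's inequality, and the decay from $|\psi_n\phi|\le\An{\psi_n\phi}$.
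\end{proof}

\end{document}
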